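# The Logarithmic Term in the Diffusion Coefficient of the Planar Random Lorentz Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a particle moving among frozen hard discs of radius $r$ in the plane. The centres form a hard-core thinning of a Poisson process, normalized so that the mean free path is close to one. For small fixed $r$ the motion is diffusive, and we prove that its diffusion coefficient is
$$D(r)=\tfrac38-\tfrac14\,r\log(1/r)+O(r).$$
The first term is the value given by the linear Boltzmann equation. The second is the non-analytic correction predicted by van Leeuwen and Weijland in 1967. The proof rests on a multiscale analysis of exit laws from discs which is uniform in $r$.

## 1 Introduction

### 1.1 The model

Fix a large constant $K$ and let $r>0$ be small. Let $\Xi$ be a Poisson process of intensity $1/(2r)$ in $\mathbb R^2$, with law $\mathbb P$. Let $\omega$ consist of the points of $\Xi$ having no other point of $\Xi$ within distance $Kr$. This thinning removes a fraction $O(r)$ of the points.

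Each $y\in\omega$ is the centre of a hard disc of radius $r$, a *scatterer*. A particle $X_t$ moves at unit speed and is reflected specularly by the scatterers. The mean free path is $1+O(r)$. The discs cover a fraction close to $\pi r/2$ of the plane, so $r$ measures the density.

### 1.2 Informal description of the results

As $r\to0$ on a bounded time interval, $X$ converges to a Markovian random flight with diffusion coefficient $3/8$. The physical coefficient $D(r)$ is defined by letting $t\to\infty$ at fixed $r$. The problem of the *density expansion* is to determine how $D(r)$ behaves for small $r$. We prove the following.

1. At all scales beyond a threshold $r^{-o(1)}$, exit laws from discs are close to uniform with high probability (Proposition 2.1).
2. For small fixed $r$ and almost every $\omega$, the rescaled trajectory converges to Brownian motion, so $D(r)$ exists (Theorem 2.1).
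3. $D(r)$ has the expansion stated in the abstract (Theorem 2.2). In particular, the limits $t\to\infty$ and $r\to0$ commute, and $D$ has no power series at $r=0$.

The third statement is the aim of this work.

### 1.3 Discussion of this work

Our starting point is the analysis of isotropic random walks in random environment by Baur [Ba], which builds on [BZ] and [BK]. Three ideas are taken from there. One propagates exit laws rather than times from scale to scale. Isotropy identifies their mean. A few bad regions are tolerated at each scale, whatever happens inside them.

Two obstacles have to be removed. First, the dynamics is deterministic, so we replace the states of the walk by short wave fronts. Second, the perturbation expansion of [Ba] does not contract in dimension two. Here Liouville's theorem supplies the gain: a local change of the scatterers acts at a distance like a dipole (Lemma 4.2). The same fact later localizes the effect of removing a single scatterer, which is the source of the logarithm.

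Other ingredients are borrowed as well. Fronts and their growth lemma are variants of the standard pairs of billiard theory [CM], treated in the manner of Lasota and Yorke. Lemma 3.2 is modelled on the matching of curves in [DZ]. Lemma 3.3 is a quantitative form of Sinai's local ergodicity, and its proof uses the principle that an integer-valued $H^{1/2}$ function is constant [Br]. Alternating large-scale regularity with concentration is an idea from quantitative homogenization [AS, GNO]. The last step to the invariance principle is Gordin's martingale method.

### 1.4 A brief history

Lorentz introduced the model in 1905 and computed its transport coefficient from the Boltzmann equation. In the 1960s it was found that formal density expansions of transport coefficients diverge [DC]. For the planar Lorentz gas, van Leeuwen and Weijland [LW] resummed the divergent terms and predicted
$$D_0/D=1-\tfrac43\,n^*\log n^*+\dots,$$
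where $n^*$ is the intensity times $r^2$. In our units $n^*=r/2$, and Theorem 2.2 confirms this coefficient. Simulations were made by Bruin [Bru].

The Boltzmann–Grad limit was established in [Ga, Sp, BBS]. Diffusive limits in which time grows as $r\to0$ are proved in [BNPP, LT, To]. They reach times polynomial in $1/r$ and give the leading term only. At fixed $r$, the periodic gas is diffusive [BS]. For recent work on aperiodic tables see [CL, DL1, DL2]; in [DL1] the central limit theorem in a random environment is described as a long-standing open problem. We know of no published theorem on the dependence of $D(r)$ on the density.

### 1.5 Open problems

We use the separation of the discs throughout, so overlapping Poisson scatterers are not covered. We do not identify the coefficient of the term of order $r$. In dimension three the logarithm is predicted one order later, and our proof does not apply.

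## 2 Basic notation and main results

### 2.1 Basic notation

**Collisions.** Let $v(\theta)=(\cos\theta,\sin\theta)$ and $n(\theta)=v(\theta+\pi/2)$. A collision is a triple $z=(y,\alpha,\theta)$ with $y\in\omega$, incoming direction $\alpha$, outgoing direction $\theta$, and $\psi=\theta-\alpha\in(0,2\pi)$. Put $p=\cos(\psi/2)$ and $\sigma=\sin(\psi/2)$. The outgoing line passes through $y+rp\,n(\theta)$. If it next hits $y'$, the next collision is
$$Fz=(y',\theta,\theta+2\arccos q),\qquad q=p-(y'-y)\cdot n(\theta)/r.\tag{2.1}$$
The set $\mathcal M_y$ of collisions with $y$ carries the probability measure $\mu=d\theta\,dp/4\pi=\sigma\,d\alpha\,d\theta/8\pi$. The map $F$ preserves $\mu$. The reversal $(\alpha,\theta)\mapsto(\theta+\pi,\alpha+\pi)$ conjugates $F$ to $F^{-1}$.

The scatterers $y_n$ of $F^nz$ form the *itinerary*. We write $T(U)=\min\{n\ge0:y_n\notin U\}$.

**Fronts.** A *front* on $y=y(W)$ is a graph $W=\{(y,w(\theta),\theta):\theta\in I\}$ over an interval, with $|w'|\le1/2$, $|w''|\le1$ and $|W|:=|I|\le1$. Under $P_W$, the angle $\theta$ is uniform on $I$.

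A *mixture* is an integral of the unnormalized measures $d\theta$ on fronts. Its *count* is the total mass of the mixing measure. Thus a random $P_W$ has count $E[1/|W|]$. A smooth multiple of $\mu$ on $\mathcal M_y$ is a signed mixture of horizontal fronts with bounded count.

**Scales.** Let $L_0$ be the least power of two above $\exp\sqrt{\log(1/r)}$. Scales are powers of two, at least $L_0$. We write $V_L(x)$ for the disc of radius $L$ around $x$. Centres are normally taken from a uniformly shifted copy of $\mathbb Z^2$, and $V_L$ is centred at the lattice point nearest to $0$. At scale $L$ put
$$H=(\log L)^3,\qquad B=H^7,\qquad m=H^{A+1},$$
with $A$ from Lemma 3.3. A front is *long* if $|W|\ge e^{-H}$. A quantity is *negligible* if it is at most $e^{-cH}$, which is smaller than any power of $r/L$.

The disc $V_L(x)$ is *regular* if every segment of length $H$ in $V_{4L}(x)$ meets a scatterer and has at most $H^2$ points of $\Xi$ within distance $3Kr$. By a union bound over a net of segments, this fails with negligible probability.

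**Test functions.** Two collisions are *$\varepsilon$-close* if they have the same itinerary and $|F^nz-F^n\tilde z|\le2^{-n}\varepsilon$ for all $n\ge0$. A function $\varphi$ with values in $[0,1]$ is *admissible* if it differs by at most $\varepsilon$ on $\varepsilon$-close collisions. Functions of the itinerary are admissible. We call $\varphi$ *invariant in $U$* if $\varphi\circ F=\varphi$ on the scatterers in $U$.

An *observable* of $V_L(x)$ is a function $f(F^{T+m}z)$, where $T=T(V_L(x))$, $0\le f\le1$, and $f$ is $2^m$-Lipschitz on each $\mathcal M_y$. It is admissible and invariant in $V_L(x)$.

**The flight chain.** From $(y,\alpha,\theta)$ this Markov chain jumps to $(y+\tau v(\theta),\theta,\theta+2\arccos p)$, with $\tau$ exponential of mean one and $p$ uniform on $[-1,1]$. Its two-step kernel is $\mathsf K$. The function $h(z)=y+\frac34v(\theta)$ is harmonic for it.

**Constants.** $C_0$ denotes absolute constants, while $C,c$ may depend on parameters already fixed. Parameters are fixed in the order $K$, $A$, $\gamma$, $\lambda=1-\gamma/2$, $\varepsilon_1$, $\varepsilon_0$, $c_0$, $\kappa$, $M$. Finally $r$ is taken small.

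### 2.2 Main results on exit laws

A regular disc $V_L(x)$ is *good* if the following hold.

- **(G1)** For every long front in $V_1(x)$, the law of $(y_T-x)/L$, with $T=T(V_L(x))$, is within Wasserstein distance $\varepsilon_0$ of the uniform law on the unit circle.
- **(G2)** For every observable $\varphi$ of $V_L(x)$, the expectation $E_W\varphi$ varies by at most $\varepsilon_1^\lambda/2$ over long fronts in $V_{2\varepsilon_1L}(x)$.

Goodness depends only on $\Xi\cap V_{5L}(x)$.

**Proposition 2.1.** *There are $\gamma,c_0>0$ such that, for every $M$ and all small $r$:*

*(i) With probability at least $1-r^{10}$, all discs $V_L(x)$ with $L_0\le L\le r^{-c_0}$ and $|x|\le1/r$ are good.*

*(ii) For $L\ge r^{-c_0}$, with probability at least $1-L^{-M}$, the disc $V_L(x)$ is good and all long fronts in it satisfy*
$$|E_W\,y_{T(V_L(x))}-y(W)|\le L^{1-\gamma}.\tag{2.2}$$

### 2.3 Main results on diffusion

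**Theorem 2.1.** *There is $K_0$ such that for $K\ge K_0$ and $r\le r_0(K)$ there exists a deterministic $D(r)$ with the following property. For almost every $\omega$ and every absolutely continuous law of the initial position and direction, $(X_{Nt}/\sqrt N)_{t\ge0}$ converges in law, as $N\to\infty$, to Brownian motion with covariance $2D(r)\,\mathrm{Id}$.*

**Theorem 2.2.** *For $K\ge K_0$, as $r\to0$,*
$$D(r)=\frac38-\frac14\,r\log\frac1r+O(r).$$

### 2.4 A short reading guide

Sections 3 and 4 are deterministic. Section 5 contains the induction step and Section 6 the initial scales. Theorem 2.1 is proved in Section 7. In Section 8 we compare the gas with and without one scatterer and obtain Theorem 2.2. The appendix treats the flight chain and the two-step estimate.

We use the Mecke formula for Poisson processes [LP] and the following inequality [BBLM, Theorem 2]. If $Z$ is a function of independent variables and $Z_i$ is obtained by resampling the $i$th one, then for $q\ge2$
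$$\|Z-\mathbb EZ\|_q\le C_q\Big\|\Big(\sum_i(Z-Z_i)^2\Big)^{1/2}\Big\|_q.\tag{2.3}$$

## 3 Some important estimates

In this section $V_L(x)$ is regular and orbits are stopped on leaving $V_{4L}(x)$. Put $k(y,y')=C_0r/|y-y'|$.

### 3.1 Growth and sliding of fronts

**Lemma 3.1.** *The image under $F$ of a mixture of mass $a$ and count $N$ is a mixture of count at most $(N+Ba)/2$. A single front on $y$ contributes at most $k(y,y')$ to the count on $y'$.*

**Proof.** It suffices to treat one front, and we use only $|w'|\le1$. Along it, $-1\le p'\le0$ and $|p''|\le C_0$.

Let $y'$ be met by some of its rays, and put $d=|y'-y|/r\ge K$. These rays form an interval, on which (2.1) gives $d-3\le q'\le d$ and $|q''|\le C_0$. Of two discs met by one ray, the farther has the larger $q'$. So the shadow of the nearer cannot lie inside that of the farther. Hence the rays hitting $y'$ first form an interval, which we call a *branch*.

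On a branch, $\theta_1=\theta+2\arccos q$ is decreasing. With $\sigma_1=\sin((\theta_1-\theta)/2)$, its inverse $\theta=w_1(\theta_1)$ satisfies
$$w_1'=-\frac{\sigma_1}{2q'-\sigma_1},\qquad|w_1'|\le C_0\sigma_1/d,\qquad|w_1''|\le C_0/d.\tag{3.1}$$
The image is the graph of $w_1$ over an interval $J$, with density $|w_1'|$. For large $K$ it is a union of fronts.

A density $f$ is the integral over $t$ of the indicators of $\{f>t\}$, and the number of components of these sets integrates to at most $\sup f+\operatorname{Var}f$. So the branch has count at most $C_0(\max\sigma_1+|J|)/d\le k(y,y')$.

If some ray of the front is tangent to $y'$, then $\sigma_1$ and $|J|$ are at most $C_0\sqrt{d|I|}$. At most one branch has no such tangent ray, since its disc covers the whole beam. By regularity, the beam meets at most $CH^2(1+2^j|I|)$ discs with $d\le2^j$, and only $j\le H$ matter. The total count is therefore at most
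$$\frac{C_0}K+CH^2\sum_{j\le H}(1+2^j|I|)\,2^{-j}\min\big(1,\sqrt{2^j|I|}\big)\le\frac14+CH^3\sqrt{|I|}\le\frac{1+B|I|}2.\qquad\square$$

The lemma yields a Markov chain of fronts $W_0=W,W_1,\dots$ such that, given $W_0,\dots,W_n$, the point $F^nz$ has law $P_{W_n}$. Moreover
$$E[1/|W_n|]\le2^{-n}/|W|+B.\tag{3.2}$$

An argument at scale $L$ will involve scales $s\ge L^\kappa$, for which "negligible" has the same meaning. By (3.2), a front which is long at one of these scales becomes long at all of them after $m$ steps, up to negligible mass. Meanwhile it moves by at most $mH$. We use this without further mention.

**Lemma 3.2.** *Let $W,\tilde W$ be graphs over $I$ whose first two derivatives are bounded by one, with $\|w-\tilde w\|_{C^1}\le\varepsilon$. Then $P_W$ and $P_{\tilde W}$ can be coupled so that the two points are $2\varepsilon$-close, except with probability $B^2\varepsilon/|I|$.*

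**Proof.** We may assume that $\varepsilon$ is small. The functions $q,\tilde q$ differ by at most $C_0\varepsilon$ in $C^1$. So an endpoint of a branch moves by at most $C_0\varepsilon/d$, where $d$ refers to the disc defining it. Since $|\arccos'|\ge1$, the inverses $w_1,\tilde w_1$ differ by at most $C_0\varepsilon/d$. By (3.1), so do their derivatives.

Match orbits with the same $y_1$ and $\theta_1$. The unmatched mass is at most $C\varepsilon\sum1/d\le CH^3\varepsilon$. The matched part is a mixture of pairs of fronts at distance $C_0\varepsilon/K$, with count bounded as in Lemma 3.1. Iterating, the total unmatched mass is at most $CH^3\varepsilon\sum_n2^{-n}(1+B|I|)\le B^2\varepsilon$.

Inverse branches contract by $C_0/K$, so orbits matched up to time $n$ satisfy the closeness condition up to that time. Let $n\to\infty$. $\square$

If $V_s(x)$ is regular for all $s\ge L$, no stopping is needed, because the factor $2^{-n}$ absorbs the growth of $H$ along the orbit.

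Let $S_\delta\varphi$ be the average of $\varphi$ over translations of $(\alpha,\theta)$ by $[-\delta,\delta]^2$, with $\varphi=0$ outside $0<\psi<2\pi$. The part of a front within $C\delta$ of that boundary has length $O(\delta)$. Hence Lemma 3.2 gives, for admissible $\varphi$,
$$|E_W\varphi-E_WS_\delta\varphi|\le CB^2\delta/|W|.\tag{3.3}$$
Averaging over translates of $W$ by at most $\varepsilon$, away from that boundary, gives likewise
$$E_W\varphi\le\Big(CB^2\varepsilon+C\varepsilon^{-2}\int_{\mathcal M_{y(W)}}\varphi\,d\mu\Big)\Big/|W|.\tag{3.4}$$

### 3.2 Leaving a region

**Lemma 3.3.** *There is an absolute $A$ such that, for $U\subset V_{3L}(x)$ and $|W|\ge e^{-H^2}$,*
$$P_W\big(T(U)>e^{H^A}\big)\le e^{-m}.$$

**Proof.** Put $\delta=\exp(-H^{A-1})$, $N=\delta^{-2}$, $j=\lceil5\log_2(1/\delta)\rceil$ and $S=S_\delta$. Write $f\approx g$ if $\|f-g\|_{L^1(\mu)}\le\delta^c$. At most $e^H$ scatterers are involved.

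*Step 1: an almost invariant set.* Let $\varphi=\min(T(U)/N,1)$. Since $\varphi\circ F\ge\varphi-1_U/N$ and $\mu$ is invariant, $\varphi\circ F^j\approx\varphi$.

Put $u=S\varphi$ and $g=u\circ F^j$. A square of side $2\delta$ is a union of horizontal fronts, so (3.2) and (3.3) give $u\approx S(\varphi\circ F^j)\approx Sg$. Consequently, up to an error $\delta^c$,
$$\int\big(S(g^2)-(Sg)^2\big)d\mu=\int g^2d\mu-\int u^2d\mu=0.$$
The integrand is the variance of $g$ over a square. Thus $g\approx Sg\approx u$. The same holds with $j+1$, so $u\approx u\circ F\approx u\circ F^{\pm j}$.

Let $\beta=B^{-20}$. Choose $t\in[\beta,2\beta]$ such that $u$ is within $\delta^{c}$ of $t$ only on a set of measure $\delta^{c'}$, and let $\mathcal A=\{u>t\}$. Composing $u$ with a Lipschitz step function gives a $\delta^{-2}$-Lipschitz $f\approx1_{\mathcal A}$. Then $f_\pm=f\circ F^{\pm j}\approx1_{\mathcal A}$. Moreover $f_+$ is admissible, and $f_-$ is admissible for the reversed dynamics.

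*Step 2: a dichotomy.* Let $Q$ be a square of side $\beta$ in some $\mathcal M_y$, at distance at least $10\beta$ from the boundary. Let $\zeta$ be a smooth cutoff, equal to one on $Q$ and supported in the doubled square.

By Lemma 3.2, for $|b|\le1$ the function $a\mapsto\int(\zeta f_+)(a+b\theta,\theta)\,d\theta$ is $C/\beta$-Lipschitz. Its Fourier transform is $\widehat{\zeta f_+}(\xi,-b\xi)$. Integrating Plancherel's identity over $b$ gives
$$\int_{|\xi_2|\le|\xi_1|}|\xi|\,|\widehat{\zeta f_+}|^2d\xi\le C\beta^{-2}.$$
By reversal, $f_-$ satisfies the same bound on the complementary cone. With $\varrho=\delta^{c}$ for small $c$, it follows that
$$\int_{|e|\ge\varrho}|e|^{-3}\|\zeta1_{\mathcal A}(\cdot+e)-\zeta1_{\mathcal A}\|_2^2\,de\le C\int\min(|\xi|,\varrho^{-1})\,|\widehat{\zeta1_{\mathcal A}}|^2d\xi\le C\beta^{-2}.\tag{3.5}$$

Suppose that $\mathcal A$ has density in $[\beta,1-\beta]$ in $Q$. Let $d(e)$ be the area of the set of $z$ such that $z,z+e\in Q$ and exactly one of them lies in $\mathcal A$. Then $\int d(e)\,de\ge\beta^5$, of which $|e|\le\beta^2$ contributes $O(\beta^6)$. Also $d(e)\le2d(e/2)$.

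So the integral of $|e|^{-3}d(e)$ over a dyadic shell increases as the shell shrinks, and it is at least $c\beta^5$ below radius $\beta^2$. The left side of (3.5) is then at least $c\beta^5H^{A-1}$. This is a contradiction for large $A$.

Moving $Q$ continuously, we conclude that each scatterer is either *full*, with $\mu(\mathcal M_y\setminus\mathcal A)\le C\beta$, or satisfies $\mu(\mathcal M_y\cap\mathcal A)\le C\beta$.

*Step 3: no scatterer is full.* On a scatterer which is not full, (3.4) with $\varepsilon=B^{-6}$ gives $E_Wf_+\le B^{-3}/|W|$.

Suppose $y$ is a full scatterer with maximal first coordinate. A quarter of $\mathcal M_y$ leaves within angle $\pi/4$ of the first axis, and so lands on scatterers which are not full. By Lemma 3.1, the integral of $f_+\circ F$ over this quarter is at most $CB^{-2}$. This contradicts $f_+\circ F\approx1_{\mathcal A}$.

Hence $\int_{\mathcal M_y}\varphi\,d\mu\le C\beta$ for every $y$, and (3.4) gives $P_W(T\ge N)\le B^{-3}/|W|$. Let $a_i=P_W(T>2iN)$. Using $N$ steps for growth and $N$ for escape,
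$$a_{i+1}\le B^{-2}a_i+2^{-N}(e^{H^2}+B).$$
Take $i=N$. $\square$

The lemma also holds for every larger $H$. Thus almost every orbit leaves $U$, forwards and backwards in time.

### 3.3 Restarting

A function $u$ of fronts is *represented on $V_s(x)$ with range $a$* if, on the long fronts there, it equals $\mathrm{const}+aE_W\varphi$ for an observable $\varphi$ of $V_s(x)$, up to $a$ times a negligible error.

**Lemma 3.4.** *(i) Start from a probability mixture of count at most $e^{H}$. Let $T\le T(V_{3L}(x))$ be a stopping time of the chain. Condition on an event determined at time $T$, of probability at least $e^{-2H^A}$. Then, up to negligible mass, $W_{T+m}$ has count at most $2B$.*

*(ii) Let $\varphi$ be admissible and invariant in $V_{2s}(x)$. If $E_W\varphi$ varies by at most $a$ over the long fronts there, it is represented on $V_s(x)$ with range $a$ plus a negligible amount.*

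**Proof.** (i) Discard $\{T>e^{H^A}\}$ by Lemma 3.3. Summing (3.2) over the values of $T$ bounds the count at time $T$ by $e^{2H^A}$. The further $m$ steps reduce this contribution by the factor $2^{-m}$.

(ii) Let $T=T(V_s(x))$ and $\delta=e^{-H}$. By (i) and (3.3), $E_W\varphi=E_W[(S_\delta\varphi)(F^{T+m}z)]$ up to a negligible error. Away from the boundary of $\mathcal M_y$, the function $S_\delta\varphi$ is an average of $E_{W'}\varphi$ over long fronts. It is $C/\delta$-Lipschitz. Truncate it to the range of these expectations. $\square$

## 4 Good discs

**Lemma 4.1.** *Suppose that $V_s(x)$ is good for $R\le s\le L$, and that $\varphi$ is admissible and invariant in $V_{2L}(x)$. Then for each such $s$, the function $E_W\varphi$ is represented on $V_s(x)$ with range $C(s/L)^\lambda$.*

**Proof.** If it is represented on $V_s(x)$ with range $a$, then (G2) and Lemma 3.4(ii) represent it on $V_{\varepsilon_1s}(x)$ with range $\varepsilon_1^\lambda a$. Iterate. $\square$

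The next lemma replaces the perturbation expansion of [Ba].

**Lemma 4.2.** *Let $L^\kappa\le\ell\le\rho/10$. Let $\omega,\omega'$ agree outside $V_\ell(x)$. Suppose that in both, $V_L$ is regular and $V_s(x')$ is good whenever $\ell\le s\le\rho$ and $|x'-x|\le\min(s^2,\rho)$. Let $U\subset V_{2L}$ be a disc containing $V_{2\rho}(x)$, and let $\varphi$ be an admissible function of the collisions at times $T(U),\dots,T(U)+m$.*

*Write $u,u'$ for $E_W\varphi$ in $\omega,\omega'$. Let $\Delta(R)$ be the supremum of $|u-u'|$ over long fronts outside $V_R(x)$. Then, up to negligible errors:*

*(i) $\Delta(3\ell)\le\operatorname{osc}u+\operatorname{osc}u'$, the oscillations being over long fronts in $V_{3\ell}(x)$.*

*(ii) $\Delta(R')\le C(R/R')^{3/4}\Delta(R)$ for $3\ell\le R\le R'\le\rho$.*

**Proof.** For $2\ell\le R\le\rho$, call the set of points within $2mH$ of $\partial V_R(x)$ the ring of radius $R$. Stopping at the entrance into $V_R(x)$ shows that $|u-u'|$ outside this ring is bounded by its supremum on the ring.

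We claim that $u-u'$ changes sign on every such ring. Consider the first-return maps of $\omega$ and $\omega'$ to the scatterers outside $U$. They are $\mu$-preserving bijections. They agree outside the set $\mathcal E$ of collisions whose orbit enters $V_R(x)$ before returning. Therefore they map $\mathcal E$ onto the same set, and
$$\int_{\mathcal E}\varphi\circ F\,d\mu\quad\text{has the same value in }\omega\text{ and }\omega'.$$
Apply Lemma 3.3 backwards from a scatterer in $V_R(x)$ to see that $\mu(\mathcal E)\ge\frac12e^{-H^A}$. By Lemma 3.4(i), an average of $u-u'$ over long fronts on the ring is thus negligible. This proves the claim, and (i) follows.

For (ii), fix a large $\Lambda$. It suffices to show that $\Delta(\Lambda R)\le\Lambda^{-3/4}\Delta(R)$ for $\ell/\varepsilon_0\le R\le\rho/\Lambda^2$, once $\varepsilon_0$ and $r$ are small. Suppose this fails along a sequence with $\varepsilon_0,r\to0$. Rescale space by $R$ and divide $u-u'$ by $\Delta(R)$.

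Lemmas 3.4(ii) and 4.1 apply to the difference in discs where $\omega=\omega'$. So a subsequence converges uniformly on $2\le|\xi|\le\Lambda^2$ to a continuous function $f$ of position, with $|f|\le1$. By (G1), $f$ has the mean value property on small circles and is harmonic.

Its non-radial Fourier modes are $O(1/\Lambda)$ on $|\xi|=\Lambda/2$, and it vanishes somewhere on that circle. Hence $|f|\le C_0/\Lambda$ there, which is a contradiction. $\square$

This fixes $\varepsilon_0$.

## 5 The induction step

### 5.1 Estimates on environments without bad discs

Let $\nu_L$ be the law of $tv(\theta)$, with $t$ uniform on $[L,2L]$ and $\theta$ uniform. Call $x$ *sound* at scale $L$ if:

- all discs with centre in $V_{3L}(x)$ and radius in $[\sqrt L,L]$ are good;
- for every long front in $V_{L^{1-\gamma_1}}(x)$, the law of $y_{T(V_t(x))}-x$, with $t$ as above, is within Wasserstein distance $L^{1-\gamma_1/2}$ of $\nu_L$.

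This depends only on $\Xi\cap V_{8L}(x)$.

**Lemma 5.1.** *There is an absolute $\gamma_1>0$ with the following property. If discs of radius $s$ are good with probability at least $1-s^{-40}$ for $\sqrt L\le s\le L$, then $x$ is sound with probability at least $1-L^{-4\gamma_1}$.*

**Proof.** Take $x=0$ and $\ell\asymp\sqrt L$. The first condition fails with probability at most $L^{-10}$.

Let $f$ be $1/L$-Lipschitz with $f(0)=0$, and put $u_t(W)=E_Wf(y_{T(V_t(0))})$. Let $Z$ be the average of $u_t$ over $t$ and over $\mu$ on the scatterer nearest to $0$. Put $Z=0$ if $V_L(0)$ is not regular. By isotropy, $\mathbb EZ=\nu_L(f)+O(H/L)$.

Assume the first condition. From a point within distance $\rho\ge\ell$ of $\partial V_t(0)$, run until the exit from a disc of radius between $16\rho$ and $32\rho$. By (G1), the orbit has then left $V_t(0)$ with probability at least $1/3$. Otherwise it is within $40\rho$ of the circle. Iterating gives
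$$|u_t(W)-f(y(W))|\le C(\rho/L)^{1/10}\tag{5.1}$$
for long fronts within distance $\rho$ of the circle.

Resample $\Xi$ in a square of side $\ell$ centred at $x'$, and suppose that the first condition still holds. Let $\rho=t-|x'|$. If $\rho<-C\ell$, nothing changes. If $|\rho|\le C\ell$, then (5.1) bounds the change of $u_t$ by $C(\ell/L)^{1/10}$. If $\rho>C\ell$, then (5.1) and Lemmas 4.1 and 4.2 bound its change near $0$ by
$$C\Big(\frac\rho L\Big)^{1/10}\Big(\frac\ell\rho\Big)^{3/4}\Big(\frac{\ell}{\ell+\min(|x'|,\rho)}\Big)^{3/4}.$$

Now average over $t$. For $|x'|>L/2$, the change of $Z$ is at most $C(\ell/L)^{11/10}$. For $|x'|\le L/2$, it is at most $C(\ell/L)^{3/4}(\ell/(\ell+|x'|))^{3/4}$. The squares of these bounds sum to $O((\ell/L)^{1/5})$. So (2.3) gives $\operatorname{Var}Z\le CL^{-1/10}$.

Apply Chebyshev's inequality to the $O(L^{2\gamma_1})$ tent functions of a grid of mesh $L^{1-\gamma_1}$. For small $\gamma_1$, with the required probability, the exit law from the nearest scatterer is within $CL^{1-\gamma_1}$ of $\nu_L$. Lemma 4.1 transfers this to all long fronts in $V_{L^{1-\gamma_1}}(0)$, with error $CL^{1-3\gamma_1/4}$. $\square$

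### 5.2 Estimates in the presence of bad discs

Put $b=\gamma_1/100$ and $\gamma=b/3$.

**Lemma 5.2.** *Let $L\ge r^{-c_0}$, and let $\ell$ be the largest scale below $L^{1-b}$. If the conclusion of Lemma 5.1 holds at scale $\ell$, then Proposition 2.1(ii) holds at scale $L$.*

**Proof.** Put $Q=L/\ell$. Take a grid of spacing $\ell^{1-\gamma_1}/2$ in $V_{2L}(x)$. The probability that $J$ grid points at mutual distance at least $20\ell$ are all unsound is at most $\ell^{-\gamma_1J}$. Choose $J$ so that this is below $L^{-M-1}$.

We may therefore assume that $V_L(x)$ is regular and that $J$ discs of radius $20\ell$ cover the unsound points. Merging and enlarging these at most $J$ times, we obtain at most $J$ discs $V_{\ell'}(x_i)$ with $\ell'\le C\ell$. They contain the $10\ell$-neighbourhood of the unsound points, and their centres are at least $10^4J^2\ell'$ apart.

Run the chain of fronts in coarse steps. From outside these discs, an *ordinary* step runs until $m$ collisions after the exit from a disc of random radius in $[\ell,2\ell]$ around the nearest grid point. Its displacement is within Wasserstein distance $C\ell^{1-\gamma_1/2}$ of $\nu_\ell$. From inside $V_{\ell'}(x_i)$, a *special* step runs until $m$ collisions after the exit from $V_{4\ell'}(x_i)$. By Lemma 3.4(i), each step ends on a long front, up to negligible probability.

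Stop after the step in which the orbit leaves $V_L(x)$. Let $n_o,n_s$ be the expected numbers of ordinary and special steps, first truncated so as to be finite.

The function $|\xi-x|^2$ of the position gives $n_o\le CQ^2+CQn_s$. The function $\sum_i|\xi-x_i|^{1/2}$ is subharmonic. By the separation of the centres, it increases by at least $c\sqrt\ell$ in every special step. So $n_s\le C\sqrt Q+C\ell^{-\gamma_1/2}n_o$. Together these give $n_o\le CQ^2$ and $n_s\le C\sqrt Q$.

For the harmonic functions $f(\xi)=((\xi-x)/L)^j$, in complex notation, it follows that
$$|E_Wf(y_T)-f(y(W))|\le C_jQ^{-1/2}.$$
The case $j=1$ gives (2.2). Finitely many $j$ give (G1).

For (G2), let $u=E_W\varphi$ for an observable $\varphi$. Let $f(\xi)$ be its value on a fixed long front near $\xi$. Away from the discs $V_{2\ell'}(x_i)$, Lemma 4.1 shows that $|u-f|$ and $|f-\nu_\ell*f|$ are at most $C\ell^{-\gamma_1/4}$.

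We may iterate the second bound $n\le Q^3$ times. Shifting $\nu_\ell^{*n}$ by $\xi$ changes it in total variation by at most $C|\xi|/(\ell\sqrt n)$. Hence, after rescaling by $L$, any sequence of such $f$ with $r\to0$ has a subsequence converging locally uniformly outside at most $J$ points. The limit is bounded and harmonic there, so it extends harmonically to the unit disc.

Stopping at the exit from a small disc around each exceptional point shows that $u$ converges to the same limit there. Thus $u$ varies by at most $C_0\varepsilon_1+o(1)$ on $V_{2\varepsilon_1L}(x)$. This is (G2) for small $\varepsilon_1$. $\square$

## 6 The initial scales

Here $H,B$ refer to the scale $1/r$, so they are powers of $\log(1/r)$. A point of $\Xi$ is *isolated* if no other lies within $r^{0.9}$. Call $\Xi$ *sparse* if $V_{1/r}$ is regular and, within $V_{4/r}$:

- each point has at most $20$ others within $r^{0.9}$;
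- each disc of radius $t$ contains at most $H(1+t^2/r)$ points;
- each unit disc contains at most $r^{-1/4}$ non-isolated points.

Poisson tail bounds show that this fails with probability at most $r^{12}$.

Let $k_0$ be the restriction of $k$ to distances at most $H^{-2}$. For sparse $\Xi$, its row sums are at most $20C_0/K+o(1)\le1/4$. A path of $n$ steps from $y$ to $y'$ has a step of length at least $|y-y'|/n$. Therefore
$$\sum_{n\ge1}k_0^n(y,y')\le Ck(y,y'),\qquad\text{where }k(y,y):=\sum_{y''\ne y}k_0(y,y'')^2.\tag{6.1}$$
Let $N_n(y)$ be the count on $y$ at time $n$, and $N_n$ the total count. Decomposing at the last step longer than $H^{-2}$, Lemma 3.1 gives
$$N_n(y')\le\sum_yN_0(y)k_0^n(y,y')+CrH^2\sum_{j<n}4^{-j}N_{n-1-j}.\tag{6.2}$$

Partition the plane into squares whose side is a small power of $r$. For a function $\varphi$, let $\tilde\varphi(\xi,\alpha,\theta)$ be the average of $\varphi(y,\alpha,\theta)$ over the isolated $y$ in the square containing $\xi$. The following is proved in the appendix.

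**Lemma 6.1.** *With probability at least $1-r^{11}$, $\Xi$ is sparse and the following holds. Let $W$ be a front on $y\in V_{2/r}$ whose rays miss all other discs within $r^{0.9}$ of $y$. Then for admissible $\varphi$ and $1\le n\le r^{-c}$,*
$$|E_W\,\varphi\circ F^{2n}-E_W\,\mathsf K^n\tilde\varphi|\le r^c/|W|.$$
*The same comparison with the flight chain holds for bounded $1$-Lipschitz functions of $(y_0,y_2,\dots,y_{2n})$.*

**Proof of Proposition 2.1.** (i) Take $c_0$ so small that $r^{-10c_0}\le r^{-c}$ in Lemma 6.1. All the discs in question are regular, up to negligible probability.

Start from a long front at scale $L$. After $m$ steps of that scale, the count is at most $2B$. By (6.2), the count on each scatterer is at most $rB^2$. So the orbit is on an isolated scatterer except with probability $r^{1/2}$, and Lemma 6.1 applies.

(G1) now follows from the invariance principle for the flight chain, Lemma 9.1(i). For (G2), take $n=cL^2/\log(1/\varepsilon_1)$. An observable satisfies $\varphi=\varphi\circ F^{2n}$ unless the orbit exits within $2n$ steps, which has probability $C\varepsilon_1+o(1)$. By Lemma 9.1(ii), $\mathsf K^n\tilde\varphi$ varies by at most $C\varepsilon_1\sqrt{\log(1/\varepsilon_1)}$ over the starting points concerned. This gives (G2) for small $\varepsilon_1$.

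(ii) Take $M\ge40$ and induct on $L$. Part (i) and the induction hypothesis give the assumption of Lemma 5.1 at scale $\ell$. Apply Lemma 5.2. $\square$

We record a consequence for Section 8. Let $L_0\le\rho\le r^{-c_0}$. By the same comparison, a long front leaves $V_{C\rho}$ within $\rho^3$ steps with probability at least $1/2$. Iterating this together with Lemma 3.1 gives $\sum_nN_n\le CB\rho^3$ for orbits killed on leaving, if $N_0=1$.

By (6.1) and (6.2), the total count which one front on $y$ sends to $y'$ before leaving $V_{C\rho}$ is thus at most
$$G(y,y')=r\rho^4+Ck(y,y').\tag{6.3}$$
The count also bounds the mass.

## 7 Proof of the invariance principle

Let $R\ge r^{-c_0}$ be the least scale such that $V_s$ is good and satisfies (2.2) for all $s\ge R$. Then $\mathbb P(R>s)\le Cs^{-M}$.

Let $\mathbb E^0$ denote expectation under the Palm law of $\omega$, with $z$ drawn from $\mu$ on $\mathcal M_0$. Under it, the sequence $(\omega-y_n,F^nz)$ is stationary. If the distinguished scatterer is placed uniformly in a unit square, the Palm law has a density in $L^2(\mathbb P)$ with bounded norm. So our probability bounds hold for it after taking square roots.

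### 7.1 The harmonic coordinate

Put $Y_L=y_{T(V_L)}$ and $u_L(W)=E_WY_L$. By (2.2) and Lemmas 3.4(ii) and 4.1,
$$\operatorname{osc}\{u_{2L}-u_L:\text{ long fronts in }V_s\}\le Cs^{\lambda}L^{-\gamma/2},\qquad R\le s\le L.\tag{7.1}$$
Hence $u_L$ converges, up to additive constants, to a function $\Phi$ of fronts. The same estimate for discs with different centres shows that $\Phi$ does not depend on the centre. Summing (7.1),
$$\operatorname{osc}\{\Phi(W)-y(W):\text{ long fronts in }V_s\}\le Cs^{1-\gamma},\qquad s\ge R.\tag{7.2}$$

Every front is long at some scale below $L_0+C|W|^{-1/10}$. So the convergence is dominated on mixtures of finite count. For a signed mixture $g\,d\mu$, we write $\int g\Phi\,d\mu$ for the resulting limit of $\int g\,(Y_L-\mathrm{const}_L)\,d\mu$. In this sense $\Phi$ is constant along orbits. Put $\Phi(y)=\int_{\mathcal M_y}\Phi\,d\mu$.

Let $\mathcal F_n$ be generated by $\omega$ and the itinerary up to time $n$, including the infinite past. Start the chain of fronts at time $-j$. By Lemma 3.1 and stationarity, $\mathbb E^0[1/|W_0|]$ is bounded uniformly in $j$. So, by (7.1), the conditional expectations of $Y_L-\int_{\mathcal M_0}Y_L\,d\mu$ given $\omega,y_{-j},\dots,y_{-1}$ are Cauchy in $L^2$ as $L\to\infty$, uniformly in $j$.

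This defines a stationary sequence $\chi_n=\mathbb E^0[\Phi-\Phi(y_n)\mid\mathcal F_n]$ in $L^2$. The variables
$$\mathfrak m_n=\Phi(y_{n+1})-\Phi(y_n)+\chi_{n+1}-\chi_n$$
are stationary, square integrable martingale differences.

### 7.2 Proof of Theorem 2.1

We first prove ergodicity. Let $f(\omega,z)$ be bounded and uniformly Lipschitz in $z$. The upper limit of its Birkhoff averages is invariant and agrees on close collisions. So the indicator of any level set is admissible and invariant in the whole plane.

By Lemma 4.1, the probability of this set is the same from every front. By Lévy's zero-one law along $(W_n)$, it is $0$ or $1$. The limit is thus a translation invariant function of $\omega$, and so is constant. Such $f$ are dense in $L^1$, which proves ergodicity.

We use the martingale functional central limit theorem [HH]. It states that if the averaged conditional covariances converge to a constant matrix and the conditional Lindeberg condition holds, then the rescaled sums converge to Brownian motion. The convergence is mixing, so it persists under absolutely continuous changes of measure [AE].

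Both conditions hold almost surely by the ergodic theorem, hence also conditionally on almost every $\omega$. Since $\max_{j\le n}|\chi_j|=o(\sqrt n)$, the limit theorem passes to $\Phi(y_n)$, and by (7.2) to $y_n$.

The time of the $n$th collision is $(\bar\tau+o(1))n$, where $\bar\tau=1+O(r)$ is the mean free path. The longest of the first $n$ flights is $o(\sqrt n)$. An absolutely continuous initial law gives an absolutely continuous first collision. Isotropy makes the covariance scalar. This proves the theorem, with
$$4D\bar\tau=\mathbb E^0|\mathfrak m_0|^2.\qquad\square\tag{7.3}$$

## 8 The diffusion coefficient

Under the Palm law, $\omega=\omega^+=\omega^-\cup\{0\}$. Here $\omega^-$ is the thinning of $\Xi$ conditioned on a *hole* at $0$, that is, on having no point within $Kr$ of $0$. Superscripts $\pm$ refer to these two configurations. For $z\in\mathcal M_0$, we evaluate $\Phi^-$ along the outgoing ray of $z$. Put
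$$g(z)=v(\theta)-v(\alpha)=2(1-p^2)\,v(\theta)+2p\sigma\,n(\theta).$$
Its integral over $\mathcal M_0$ vanishes, and its average over $p$ is $\frac43v(\theta)$. We shall prove
$$\mathbb E^0[g\cdot\Phi^+]=1+O(r),\qquad\mathbb E^0[g\cdot\Phi^-]=\tfrac83D+O(r),\tag{8.1}$$
$$\mathbb E^0[g\cdot(\Phi^+-\Phi^-)]=\tfrac23\,r\log(1/r)+O(r).\tag{8.2}$$
Together these give Theorem 2.2.

Take $M$ large. Outside an event of probability $r^4$, both configurations have the following properties: Lemma 6.1 holds, all discs $V_s(x)$ with $s\ge L_0$ and $|x|\le s^2$ are good, and $R\le2r^{-c_0}$.

On the exceptional event, the quantities estimated below are bounded by $CR^2$ by (7.2), so they contribute $O(r)$. We work on its complement. There (7.1) holds for all $s\ge L_0$ and $L\ge\max(s,R)$.

### 8.1 A local expansion

Let $k_*(y)$ be the sum of $k(y,y')$ over the scatterers $y'\ne y$ within $r^{0.9}$ of $y$.

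**Lemma 8.1.** *Let $s$ be the largest scale below $r^{-c_0}$, and let $L\ge R$. There is a vector $a_L$ such that every front on $y\in V_{s/2}$ satisfies*
$$|u_L(W)-a_L-E_Wh|\le\big(r^c(1+|y|)+Ck_*(y)\big)/|W|.$$
*The same holds for $\Phi$.*

**Proof.** For $|W|\le r^{10}$ the bound follows from (7.2). By (7.1), we may then replace $u_L$ by $u_R$. For $|y|\ge s^{1-\gamma/2}$, the bound follows from (2.2).

For smaller $|y|$, suppose first that Lemma 6.1 applies to $W$. Take $n\asymp s^{2-\gamma/2}$. The orbit is unlikely to leave $V_R$ within $2n$ steps. So, if $c_0$ is small,
$$u_R(W)=E_W\mathsf K^n\tilde Y_R+O(r^c/|W|).$$
By (2.2), $\mathsf K\tilde Y_R=h+O(s^{1-\gamma})$. Since $\mathsf Kh=h$, Lemma 9.1(ii) shows that $\mathsf K^n\tilde Y_R-h$ differs from a constant by at most $C(1+|y|)s^{1-\gamma}/\sqrt n\le r^c(1+|y|)$.

A general front splits into boundedly many fronts of the kind just treated, and branches leading to scatterers within $r^{0.9}$. The latter have total mass and image count at most $Ck_*(y)$, and the count is at most $1/4$. On them $h$ changes by $O(1)$. Iterating this splitting gives a geometric series, which proves the bound. $\square$

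In particular, $u_L$ is represented on $V_\rho$ with range $C\rho$ for every $\rho\ge L_0$, uniformly in $L\ge\max(\rho,R)$. To see this, represent each term of $u_R+\sum(u_{2L'}-u_{L'})$ by Lemma 4.1. Then use Lemma 8.1 or (7.1), followed by Lemma 3.4(ii).

### 8.2 Two identities

Write $\xi=y_1-y_0$ and $\nabla\Phi=\Phi(y_1)-\Phi(y_0)$. Suppose that $j\in L^2$ is stationary, and that $j$ and $j\circ F^{-1}$ have the same integral over each $\mathcal M_y$. Then
$$\mathbb E^0[j\cdot\nabla\Phi]=\mathbb E^0[j\cdot\xi].\tag{8.3}$$
Indeed, $\int j\cdot(f(y_1)-f(y_0))\,d\mu=0$ for finitely supported $f$. Take $f(y)=\eta(y/L)(\Phi(y)-y)$ with a smooth cutoff $\eta$. Divide by $L^2$, and use (7.2) and the spatial ergodic theorem.

**Proof of (8.1).** The incoming direction at time $1$ is $\theta$. By stationarity and (8.3) with $j=v(\theta)$,
$$\mathbb E^0[g\cdot\Phi^+]=\mathbb E^0[v(\theta)\cdot\nabla\Phi]=\mathbb E^0[v(\theta)\cdot\xi]=1+O(r).$$

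For the second identity, the martingale property and stationarity of $\chi$ give
$$\mathbb E^0|\mathfrak m_0|^2=\mathbb E^0|\nabla\Phi+\chi_1|^2-\mathbb E^0|\chi_0|^2=\mathbb E^0[\nabla\Phi\cdot j],\qquad j=\nabla\Phi+2\chi_1.$$
Since $\chi_0$ integrates to zero over $\mathcal M_0$, the integral of $j$ is $-\int_{\mathcal M_0}\nabla\Phi\,d\mu$. By reversal, so is that of $j\circ F^{-1}$. Hence (7.3) and (8.3) give
$$4D\bar\tau=\mathbb E^0\big[\xi\cdot(2\Phi-\Phi(y_0)-\Phi(y_1))\big].$$

Let $\tau$ be the length of the flight. The vectors $\xi$ and $\tau v(\theta)$ differ by $r$ times the difference of the two collision normals. Each normal is a smooth function of its collision. So, by Lemma 8.1, replacing $\xi$ by $\tau v$ costs $O(r)$.

Let $a(x)$ be the average of the $\Phi(y)$, weighted by a smooth bump of radius one around $x$. By Lemma 8.1, $a$ is $C$-Lipschitz near the origin. Under reversal of the flight, $v$ changes sign, while $\int_0^\tau a(X_t)\,dt$ and $\tau(\Phi(y_0)+\Phi(y_1))$ do not. Therefore
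$$2D\bar\tau=\mathbb E^0\int_0^\tau v\cdot(\Phi-a(X_t))\,dt+O(r).\tag{8.4}$$

The expression $\bar\tau^{-1}\mathbb E^0\int_0^\tau\cdot\,dt$ is the average over a stationary position outside the scatterers and a uniform direction. The line with parameters $(\theta,p)$ relative to a centre $x$ passes through $x+rp\,n$. Translation invariance thus gives
$$\mathbb E^0[g\cdot\Phi^-]=(1+O(r))\,\mathbb E^0\int_0^\tau\!\!\int_{-1}^1g(\theta,p)\cdot\big(\Phi-a(X_t-rpn)\big)\,1_{\{\text{hole at }X_t-rpn\}}\frac{dp}2\,dt.$$
Replacing $a(X_t-rpn)$ by $a(X_t)$ costs $O(r)$. If we also drop the indicator, we obtain $\frac43$ times the integral in (8.4), as required.

It remains to show that dropping the indicator costs $O(r)$. The integral of $g\,1_{\{\text{no hole}\}}$ along the flight is at most $Cr$ times the number of points of $\Xi$ within $2Kr$ of the flight. Along a branch, each such point contributes variation $O(r)$. After one step, this signed measure therefore has count at most $rH^Ck(0,y_1)$ on $y_1$.

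By Lemma 8.1 and the Mecke formula, we may replace $\Phi$ by a constant plus $h\circ F$ at a cost $r^{1+c}$. What remains is at most $Cr$ times the expectation of $1+\tau$ times that number of points. This is $O(r)$. $\square$

### 8.3 Removing one scatterer

Let $\kappa\le c_0/100$ be the reciprocal of an integer, and put $\ell=L_0^{1/\kappa}=r^{-o(1)}$.

**Lemma 8.2.** *For large $L$ of the form $\ell^{2^j}$, we have $|u_L^+-u_L^-|\le r$ on long fronts in $V_{2\ell}\setminus V_{\ell/2}$.*

**Proof.** Let $e(s)$ be the supremum of $|u_L^+-u_L^-|$ over long fronts in $V_{2s}\setminus V_{s/2}$, and set $e(L)=0$. Represent $u_L^+$ on $V_s$ by a function $\varphi$ of range $Cs$; for $s=L$ use $Y_L$ itself. Let $u^\pm=E_W^\pm\varphi$.

By the construction in Lemma 3.4(ii), $u^--u_L^-$ is an average of $u_L^+-u_L^-$ over fronts near $\partial V_s$, up to a negligible error. So $e(\sqrt s)\le e(s)+\Delta(\sqrt s/2)$, where $\Delta$ refers to $u^+-u^-$ as in Lemma 4.2.

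Apply that lemma with inner radius $\rho=s^\kappa$. By Lemma 4.1, the functions $u^\pm$ oscillate by at most $s^{1/10}$ on $V_{C\rho}$. This gives
$$\Delta(\sqrt s/2)\le Cs^{1/10}(\rho/\sqrt s)^{3/4}\le s^{-1/4}.$$
For $s\ge r^{-8}$ this is at most $rs^{-1/8}$.

For $s<r^{-8}$ we gain a factor $r$ as follows. Start from a long front at distance about $4\rho$ from $0$. Run until the orbit hits the disc at $0$ or leaves $V_{\Lambda\rho}$, with $\Lambda$ a large constant. By (3.2) and (6.3), hitting has probability at most $r\rho^5$. The two continuations then differ by at most $Cs^{1/10}$, by Lemma 4.2(i). On leaving, they differ by at most $\Delta(5\rho)/2$, by Lemma 4.2(ii).

Thus $\Delta(5\rho)\le Cr\rho^5s^{1/10}$, and again $\Delta(\sqrt s/2)\le rs^{-1/8}$. Sum over $s=\ell^2,\ell^4,\dots,L$. $\square$

### 8.4 Proof of Theorem 2.2

It remains to prove (8.2). Follow an orbit from $\mathcal M_0$ until it leaves $V_\ell$ or returns to the disc at $0$. Until then, it is an orbit of both configurations. Orbits that leave contribute $O(r)$, by Lemma 8.2.

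At a return, let $z^+$ be the collision with $0$, and let $z^-$ be the next collision in $\omega^-$. Lemmas 8.1 and 8.2 show that $|a_L^+-a_L^-|\le r^c$.

*Step 1: replacing $\Phi^\pm$ by $h$.* We use (6.3) with $\rho=\ell$. The points $z^+$ have count at most $CG(0,0)$. By the Mecke formula, $\mathbb E^0k(0,0)\le Cr\log(1/r)$, and
$$\mathbb E^0\big[G(0,0)(r^c+k_*(0))\big]\le r^{1+c/2}+C\,\mathbb E^0\sum_yk(0,y)^3=O(r).$$

The points $z^-$ have count at most $C\sum_{y'}G(0,y')k(y',y'')$ on $y''$. Only those $y''$ occur which lie behind the disc at $0$ as seen from $y'$, in a sector of angle $Cr/|y'|$. The Mecke formula bounds the corresponding error in Lemma 8.1 by
$$r^{c-o(1)}\,\mathbb E^0\sum_{|y'|\le H}k(0,y')^2=O(r).$$
So the left side of (8.2) equals
$$\mathbb E^0\big[g\cdot(h(z^+)-h(z^-));\ \text{return before leaving }V_\ell\big]+O(r).\tag{8.5}$$

Suppose that the returning particle has velocity $v$ and a uniform impact parameter, and that the flight beyond $0$ is that of the flight chain. Then $h(z^+)$ has mean $-v/4$ and $h(z^-)$ has mean $3v/4$. Their difference has mean $-v$.

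*Step 2: returns after one collision.* By the Mecke formula, the intermediate scatterer has intensity $d\tau\,dp_1/2$ in terms of the flight length $\tau$ and its impact parameter $p_1$. Lengths $\tau\le Cr$ contribute $O(r)$.

For larger $\tau$, (2.1) shows that the returning parameters satisfy
$$\frac{dp_1}2=\frac r{2\tau}\big(1+O(r/\tau)\big)\frac{dq}2,\qquad v=-v(\theta)+O(r/\tau),$$
where $q\in(-1,1)$ is the impact parameter at $0$. The scatterer is retained and both flights are unobstructed with probability $1-O(\tau)$. This probability is also at most $Ce^{-c\tau}$.

The flight beyond $0$ runs through an unconditioned part of $\Xi$, except within distance $O(r)$ of the origin. So its contribution agrees with that of the flight chain up to $O(\sqrt\tau)$. Since $g\cdot v(\theta)$ has mean $4/3$, these returns contribute
$$\int_{Cr}^1\Big(\frac43+O\big(\sqrt\tau+r/\tau\big)\Big)\frac r{2\tau}\,d\tau+O(r)=\frac23\,r\log\frac1r+O(r).$$

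*Step 3: all other returns.* We may restrict to at most $\ell^4$ collisions, up to a negligible error.

Suppose first that the last scatterer $y'$ before the return was hit earlier. By (6.3), this has probability at most $C\sum_{y'}G(0,y')G(y',y')k(y',0)$. The origin is omitted from the sum defining $k(y',y')$, since we stop at the first return. The expectation is $r^{2-o(1)}$.

Otherwise we apply the Mecke formula to $y'$. Whatever the earlier path, the probability of hitting a new scatterer and then the disc at $0$ is at most
$$\sup\int_0^H\frac{Cr}{r+|x+tv|}\,dt\le CrH,\tag{8.6}$$
the supremum being over all lines.

Call a polygon *generic* if each vertex, including $0$, is at distance at least $r^{1/2}$ from all segments not incident to it, and no two segments are within angle $r^{1/4}$ of being parallel. The returning flight and its continuation count as one segment, incident to $0$.

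For a generic polygon, the tubes of width $2r$ around the segments overlap in area $O(r^{7/4}\ell^{8})$. Thinning changes the rates by a factor $1+O(r)$. So the Mecke formula gives the polygon the density $\prod e^{-\tau_i}d\tau_i\,dp_i/2$ of the flight chain, up to a factor $1+O(r^{1/2})$.

The flight chain is generic for $\ell^4$ steps with probability $1-O(r^c)$. Hence so is the true orbit, followed in $\omega^-$. By (8.6), loops whose initial part is not generic contribute $O(r^{1+c})$. So do loops that become non-generic only in their last two segments. This follows from Hölder's inequality, since the weight of the last step is $O(r/|y'|)$ and $|y'|^{-3/2}$ has bounded mean under the flight chain.

The remaining loops can be computed with the flight chain. From a collision at $y$ with incoming direction $\alpha$, it reaches the disc at $0$ directly with probability $(1+O(r^{c}))\,r\sigma e^{-|y|}/(2|y|)$. Here $\sigma$ belongs to the deflection from $\alpha$ to the direction of $-y$. It arrives with velocity $-y/|y|$, up to $O(r^c)$. Hence these returns contribute
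$$r\sum_{j\ge2}E\big[g\cdot f(y_j,\alpha_j);\ j<T(V_\ell)\big]+O(r^{1+c}),\qquad f(y,\alpha)=\frac{\sigma e^{-|y|}}{2|y|}\,\frac y{|y|}.$$
The function $f$ is odd under $(y,\alpha)\mapsto(-y,\alpha+\pi)$. By Lemma 9.1(iii), the sum without the restriction $j<T(V_\ell)$ is bounded. By the strong Markov property, so is the part with $j\ge T(V_\ell)$. These returns therefore contribute $O(r)$.

Thus (8.5) equals $\frac23r\log(1/r)+O(r)$, which is (8.2). By (8.1),
$$1-\tfrac83D=\tfrac23\,r\log(1/r)+O(r).\qquad\square$$

## 9 Appendix

### 9.1 The flight chain

**Lemma 9.1.** *(i) The positions satisfy an invariance principle with non-degenerate isotropic covariance, and*
$$P\big(\max_{j\le n}|y_j-y_0|\ge t\big)\le Ce^{-ct^2/n}+Ce^{-ct}.$$

*(ii) The laws at time $n$ of two chains started at positions $y,y'$ differ in total variation by at most $C(1+|y-y'|)/\sqrt n$.*

*(iii) If $|f(y,\alpha)|\le e^{-|y|}/|y|$ and $f(-y,\alpha+\pi)=-f(y,\alpha)$, then $|Ef(y_j,\alpha_j)|\le Cj^{-3/2}$ for $j\ge2$, uniformly in the initial state.*

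**Proof.** The sequence $h(z_j)$ is a martingale whose increments have exponential moments. The directions form a random walk on the circle. This gives (i).

The deflection has a positive density on $(0,2\pi)$. So over a block of boundedly many steps, the law of displacement and final direction dominates a multiple of the product of the uniform laws on a small disc and on the circle. Call a block a *renewal* if it is drawn from this component.

Among $n$ steps there are at least $cn$ renewals, except with probability $e^{-cn}$. Their displacements have a sum whose density has gradient $O(n^{-1/2})$ in $L^1$ and $O(n^{-3/2})$ in $L^\infty$. For (ii), use the same renewal blocks in both chains and couple the directions after the first one.

For (iii), condition on the last renewal before time $j$ ending at time $j-i$. The variable $i$ has exponential tails. Given $y_{j-i}=y$, the mean of $f$ is an odd function $f_i(y)$ with $\int|y||f_i|\le Ci$. Integrate it against the Lipschitz density of $y_{j-i}$. The event of few renewals is handled by Hölder's inequality, since $E|y_j|^{-3/2}\le C$ for $j\ge2$. $\square$

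### 9.2 Proof of Lemma 6.1

Let $\beta$ be a small power of $r$. We first treat $n=1$.

*A concentration estimate.* Fix $y,y''\in\Xi$. Let $g_1,g_2$ be tent functions on $\mathcal M_y,\mathcal M_{y''}$, of mesh a fixed power of $\beta$. Let $Z$ be the integral of $g_1(z)g_2(F^2z)$ over orbits $y\to y'\to y''$, with $y'$ retained and both flights avoiding all other discs around points of $\Xi$. Points within $r^{0.9}$ of $y$ or $y''$ are ignored.

Insert a Lipschitz cutoff which keeps both flight lengths $\tau_1,\tau_2$ in $[\beta,H]$, and keeps the deflection at $y'$ at least $\beta$ away from $0,\pi,2\pi$. This removes flight chain probability $O(\beta)$.

By (2.1), the orbits through a given $y'$ have measure
$$(1+O(r^{1/2}))\,J\,\frac{dp\,dp''}{4\pi},\qquad J=\frac{r^2\sigma_1}{2\tau_1\tau_2}.$$
Both flights are clear with probability $(1+O(r^{1/2}))e^{-\tau_1-\tau_2}$. On the other hand, the change of variables $dy'=\tau_1d\tau_1d\theta$, $dy''=(2\tau_2/\sigma_1)\,d\tau_2\,dp_1$ gives
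$$d\theta\,d\tau_1\,\frac{dp_1}2\,d\tau_2\,\frac{dp''}2=J\,\frac{dy'}{2r}\,\frac{dy''}{2r}\,dp''.$$
So, by the Mecke formula, $\mathbb EZ$ equals $2r$ times the corresponding density of $\mathsf K$ at $y''$, up to a factor $1+O(r^{1/2})$.

Resample $\Xi$ in a square of side $r$ at $x$. Nothing changes unless the square contains a point before or after. In that case, regularity shows that at most $H^C(1+|x-y|^{-1}+|x-y''|^{-1})$ scatterers $y'$ are affected, each of weight at most $Cr^2/\beta^2$.

By sparseness, the squares of these changes sum to at most $r^4\beta^{-4}H^Cr^{-1.8}$. These Poisson bounds hold in every $L^q$. So (2.3) gives $\|Z-\mathbb EZ\|_q\le C_qr^{1.05}$.

Take $q$ large and use the Mecke formula for the union bound over $y,y''$. With probability at least $1-r^{12}$, we get $|Z-\mathbb EZ|\le r^{1.04}$ for all $y,y'',g_1,g_2$.

*Comparison of kernels.* By (3.2) and (3.3), we may replace $P_W$ by a Lipschitz average of its translates at scale $\beta$, and $\varphi$ by $S_\beta\varphi$. The cost is $CB^3\beta/|W|$. Only a fraction $C\beta/|W|$ of the translated rays meets a disc within $r^{0.9}$ of $y$.

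Expand both functions in the tent functions and sum over isolated $y''$. Take the side of the averaging squares to be a high power of $\beta$, still a small power of $r$. Each square then contains its expected number of isolated points up to a factor $1+O(r^{1/4})$, and $\mathbb EZ/r$ is nearly constant on it. The fluctuations contribute at most $r^{0.04}\beta^{-C}$.

The density of $\mathsf K$ is a constant times $e^{-\tau_1-\tau_2}\sigma_1\sigma_2/|\sin\psi_1|$. It is Hölder continuous in $L^1$ under translations of its variables and under motions of the initial state. So the smoothing can be removed again.

We obtain $E_W\varphi\circ F^2\ge E_W\mathsf K\tilde\varphi-r^c/|W|$. Applying this to $1-\varphi$ gives the case $n=1$.

*Iteration.* Given its final position, $\mathsf K$ is a mixture of horizontal fronts of bounded count. Apply the case $n=1$ on each isolated scatterer of a square and average. This gives
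$$\mathsf K\,\widetilde{\varphi\circ F^2}=\mathsf K^2\tilde\varphi+O(r^c).$$
Since $\varphi\circ F^2$ is admissible, induction proves the lemma, with a smaller $c$. For functions of the path, use backward induction, with the squares already visited as parameters. $\square$
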